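\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{{\boldsymbol i}}
\newcommand{\Dfd}{D_{\mathrm{fd}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\per}{per}
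\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Conj}{Conj}

\title[Cluster algebras of positive braids]{Isomorphisms between cluster algebras arising from positive braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A positive element $b$ of a braid group $\Br$ of finite $ADE$ type determines a cluster algebra, realized both by a localized bosonic extension and by a braid variety. We classify all isomorphisms between these cluster structures for braids divisible by $\Delta^{20}$, where $\Delta$ is the half twist. Two of them are isomorphic if and only if the Dynkin types agree and the braids are conjugate up to a diagram automorphism. The cluster modular group is the centralizer of $b$ in $\Br\rtimes\Aut(I)$ modulo $b\Delta^2$. The proof realizes the cluster category as a singularity category and recovers the braid from a hidden grading on its morphisms. As applications, we compute the cluster modular groups of Hernandez--Leclerc categories of large level and of configuration spaces of sufficiently many flags, in every $ADE$ type.
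\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cluster algebra is usually presented by a single seed. It is difficult to decide whether two seeds are mutation equivalent, and to find all the equivalences between them. For one seed, the second question asks for the \emph{cluster modular group}. Answers are known for acyclic quivers and for surfaces (\cite{ASS12,BS15}), where all the clusters can be described.

Let $I$ be a connected Dynkin diagram of type $ADE$, with braid group $\Br$, positive monoid $\Br^+$ and half twist $\Delta$. An element $b\in\Br^+$ with expression $\ii$ gives two cluster algebras. The localized bosonic extension $\widetilde{\mathbb A}_\C(b)$ comes from representations of quantum affine algebras (\cite{KKOP25}). The coordinate ring of the braid variety $X(\underline\Delta\ii)$ comes from configurations of flags (\cite{SW21,CGGLSS25}). These algebras are isomorphic by work of Qin, and Huh, Jung, Kim and Park \cite{HJKP26} matched their seeds arising from $i$-boxes and from Demazure weaves. We write $Q(\ii)$ for the mutable part of the standard quiver.

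Some isomorphisms between the cluster structures of different braids are well known. One may apply an automorphism of $I$, or move the first letter of $\ii$ to the end (\cite{SW21,CGGLSS25}). In this paper, we prove that for sufficiently twisted braids there are no others, and we find all the relations among them.

Let $b\in\Br^+$ and $b'\in\Br'^+$ be braids of types $I$ and $I'$, each divisible by the twentieth power of its half twist. Theorem~\ref{thm:main} gives a bijection
\[
\left\{\begin{array}{c}\text{cluster isomorphisms}\\ \text{from $b'$ to $b$}\end{array}\right\}
\ \simeq\
\langle b\Delta^2\rangle\,\big\backslash\,
\bigl\{(\gamma,\pi)\bigm|\gamma\,\pi(b')\,\gamma^{-1}=b\bigr\},
\]
where $\gamma\in\Br$ and $\pi\colon I'\to I$ is an isomorphism of diagrams. Thus \emph{the mutation class of $Q(\ii)$ determines the Dynkin type and the conjugacy class of $b$}, up to diagram automorphisms. For $b'=b$, it identifies the cluster modular group as
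\begin{equation}\label{eq:group}
\mathsf G(b)\simeq Z_{\Br\rtimes\Aut(I)}(b)\big/\langle b\Delta^2\rangle .
\end{equation}

Every braid satisfies the hypothesis after multiplication by a central element, and the exponent does not depend on the type. Some hypothesis is needed. Indeed, $(\sigma_1\cdots\sigma_{k-1})^m$ on $k$ strands and $(\sigma_1\cdots\sigma_{m-1})^k$ on $m$ strands have mutation equivalent quivers. We have not tried to optimize the exponent, and we make no claim about less twisted braids.

We remark on the closest earlier work. Fraser \cite{Fra20} constructed braid symmetries of Grassmannians, conjectured a description of their cluster modular groups, and proved it for $\mathrm{Gr}(3,9)$ and $\mathrm{Gr}(4,8)$. Goncharov and Shen \cite{GS19} constructed braid symmetries for general Dynkin types, and Hughes \cite{Hug24} compared cluster modular groups with Legendrian loops. For algebraic links, Fomin, Pylyavskyy, Shustin and Thurston \cite{FPST22} conjectured that the mutation class of the quiver determines the link. The main contribution here is the upper bound: every cluster isomorphism comes from a conjugation. We do not assume that $b$ is periodic, and we need no description of all the clusters.

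The proof starts from the derived preprojective algebra $A$ of type $I$. The braid group acts on its category $\cD$ of finite-dimensional modules by spherical twists. The braid $b$ defines a noncommutative hypersurface in $A$, and its singularity category $\cC_b$ is the cluster category of $Q(\ii)$ (Theorem~\ref{thm:cat}). This is a non-reduced analogue of \cite{BIRS09,GLS11}. A related categorification by weaves, which we do not use, is due to Casals and Christ (see \cite{Cas26}).

Put $\beta=b\Delta^2$. Objects $X,Y\in\cD$ killed by a certain central element give objects $FX,FY\in\cC_b$, and
\[
\Hom_{\cC_b}(FX,FY)=\bigoplus_{t\in\Z}\Hom_\cD(X,\beta^tY).
\]
We call $t$ the \emph{winding number}. There are two key steps. First, the vanishing of three self-extension groups forces an object of $\cC_b$ with scalar endomorphisms to be of the form $FX$ (Theorem~\ref{thm:lift}). Second, an equivalence $\cC_{b'}\to\cC_b$ respects the morphisms of winding number zero between the simple modules (Proposition~\ref{prop:simples}). Hence it takes the simple modules to the simple objects of a heart in $\cD$, and this heart gives the conjugating braid.

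Section~\ref{sec:pre} collects the background. Section~\ref{sec:A} constructs a Rees algebra from $b$, and Section~\ref{sec:C} constructs $\cC_b$ and its cluster structure. Section~\ref{sec:wind} introduces winding numbers, and Section~\ref{sec:comp} proves the main theorem. Sections~\ref{sec:links} and~\ref{sec:qaa} give applications to links, configurations of flags and quantum affine algebras.

\medskip
\noindent\textbf{Convention.}
\begin{enumerate}[(a)]
\item We work over $\C$. Modules are left dg modules, and tensor products over dg algebras are derived. We write $\Hom^j(X,Y)=\Hom(X,Y[j])$.
\item A complex is \emph{connective} if it has no cohomology in positive degrees. We denote by $\per$ the category of perfect modules, and by $\Dfd$ the category of modules with finite-dimensional total cohomology.
\item Triangulated categories carry their natural dg enhancements. Quotients are dg quotients, and equivalences are induced by quasi-equivalences.
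\end{enumerate}

\section{Preliminaries}\label{sec:pre}

\subsection{Braid groups}
Let $\sigma_i$ $(i\in I)$ be the generators of $\Br$, and let $\ell\colon\Br\to\Z$ be the length homomorphism. Put $\Br^{\ge m}=\Delta^m\Br^+=\Br^+\Delta^m$. The element $\Delta^2$ is central and equals $c^h$, where $c$ is a Coxeter element and $h$ is the Coxeter number. Every $\sigma_i$ is a left divisor of $\Delta$, and every positive braid is a left divisor of a power of $\Delta^2$.

\begin{lemma}\label{lem:path}
Suppose that $\gamma\in\Br^+$ and that $b$ and $\gamma^{-1}b\gamma$ lie in $\Br^{\ge20}$. Then $\gamma$ has an expression all of whose prefixes $p$ satisfy $p^{-1}bp\in\Br^{\ge19}$.
\end{lemma}

\begin{proof}
By the convexity theorem of Garside theory (\cite{EM94,Pic01}), we have $\gamma=x_1\cdots x_n$, where each $x_k$ divides $\Delta$ and the conjugate of $b$ by each $x_1\cdots x_k$ lies in $\Br^{\ge20}$. If $y$ is a left divisor of $\Delta$ and $x\in\Br^+$, then $y^{-1}\Delta^{20}xy=(y^{-1}\Delta)\Delta^{19}xy\in\Br^{\ge19}$.
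\end{proof}

\subsection{Cluster algebras and $i$-boxes}
We follow \cite{HJKP26}. Let $\ii=(i_1,\dots,i_r)$ be an expression of $b\in\Br^+$. Let $k^+$ and $k^-$ be the next and the previous positions of color $i_k$. We call $k$ \emph{frozen} if $k^+$ does not exist. The quiver $Q(\ii)$ has the non-frozen positions as vertices. Its arrows are $k^+\to k$, and $k\to l$ whenever $k<l<k^+<l^+$ and $i_k,i_l$ are adjacent. Up to relabeling, a commutation move preserves the seed, and a braid move at positions $k,k+1,k+2$ mutates it at $k$ (\cite{SW21}).

An \emph{$i$-box} is an interval $[a,a']$ with $i_a=i_{a'}$. An \emph{admissible chain} is obtained by growing an interval from one point to $[1,r]$, one position at a time. At each step we record the largest $i$-box of the new position's color in the current interval. Any two chains are connected by box moves, each of which changes at most one box. The largest boxes of each color in $[1,r]$ are \emph{frozen}.

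A \emph{cluster isomorphism} from $b'$ to $b$ is a bijection of non-frozen cluster variables that preserves clusters and mutable quivers and commutes with mutation. It is specified by a mutation sequence $\mu$ and an isomorphism $\mu Q(\ii')\simeq Q(\ii)$. We denote the set of cluster isomorphisms by $\Iso(b',b)$, and put $\mathsf G(b)=\Iso(b,b)$.

\subsection{Quivers with potential}\label{sec:QP}
Let $(Q,W)$ be a Jacobi-finite quiver with potential, where $Q$ has no loops or $2$-cycles. Let $\Gamma=\Gamma(Q,W)$ be its complete Ginzburg algebra, and put $\cC(Q,W)=\per\Gamma/\Dfd(\Gamma)$. The potential is \emph{rigid} if every cycle is cyclically equivalent to an element of the Jacobian ideal. We use the following facts.
\begin{enumerate}[(P1)]
\item The category $\cC(Q,W)$ is Hom-finite and $2$-Calabi--Yau. The object $\Gamma$ is cluster-tilting in it, and $\Gamma\simeq\tau_{\le0}\REnd_{\cC(Q,W)}(\Gamma)$ (\cite{Ami09}).
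\item Rigid potentials are nondegenerate. Rigidity is preserved by mutation and by restriction to a full subquiver (\cite{DWZ08}).
\item There is an equivalence $\cC(\mu_k(Q,W))\simeq\cC(Q,W)$ that takes the standard cluster-tilting object to the mutation of $\Gamma$ at $k$ (\cite{KY11}).
\item Call an object \emph{reachable} if it is a summand of an iterated mutation of $\Gamma$. For nondegenerate $W$, the reachable indecomposable objects correspond bijectively to the cluster variables, compatibly with mutation and quivers (\cite{CKLP13}).
\item The dg quotient of $\Gamma$ by a set of vertices is the Ginzburg algebra of the restriction to the remaining vertices (\cite{Kel11,KaY18}).
\end{enumerate}

\begin{lemma}\label{lem:pot}
Any two rigid potentials on $Q$ are right equivalent.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the arrow ideal, and let $G_n$ be the algebraic group of automorphisms of $\C Q/\mathfrak m^n$ fixing the vertices. It acts on the vector space of potentials modulo $\mathfrak m^n$. The tangent space to the orbit of $W$ is the image of the Jacobian ideal. Thus a rigid potential has an open orbit, and there is only one open orbit.

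Hence the set $Z_n\subset G_n$ of elements carrying one potential to the other is a nonempty coset of a closed subgroup. The images of $Z_{n'}$ in $G_n$, for $n'\ge n$, form a decreasing sequence of such cosets, so they stabilize. Therefore $\varprojlim Z_n\neq\emptyset$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\cS_0\subset\cS$ be full subcategories of a dg category $\cE$. Suppose that every $X\notin\cS$ has a morphism $X\to X'$, with $X'\in\cS_0$, inducing $\cE(X',Y)\simeq\cE(X,Y)$ for all $Y\in\cS$. Then $\cS/\cS_0$ is the quotient of $\cE$ by $\cS_0$ and the objects outside $\cS$. The dual statement also holds.
\end{lemma}

\begin{proof}
The cones of $X\to X'$ are left orthogonal to $\cS$. Dividing by them leaves $\cS$ unchanged and identifies $X$ with $X'$.
\end{proof}

\section{Derived preprojective algebras}\label{sec:A}

\subsection{Braid symmetries}
Orient $I$, and let $H$ be the resulting path algebra. The \emph{derived preprojective algebra} $A$ is freely generated over $\C^I$ by arrows $a,a^*$ of degree $0$ and loops $t_i$ of degree $-1$, with $d(\sum t_i)=\sum[a,a^*]$. It is the tensor algebra $\bigoplus_{l\ge0}\theta^l$ of the invertible $H$-bimodule $\theta$ that induces the inverse Auslander--Reiten translation. It is smooth, and $H^0(A)$ is the preprojective algebra $\Pi$. Put $\cD=\Dfd(A)\subset\per A$. We have (\cite{Kel11})
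\begin{equation}\label{eq:CY}
\Hom^j(X,Y)^*\simeq\Hom^{2-j}(Y,X)\qquad(X\in\cD,\ Y\in\per A).
\end{equation}
Let $P_i=Ae_i$, and let $S_i$ be its simple quotient. The space $\Hom^j(S_i,S_l)$ is $\C$ if $i=l$ and $j\in\{0,2\}$, or if $i,l$ are adjacent and $j=1$. It is zero otherwise.

Let $J_i$ be the kernel of $A\to\End_\C(S_i)$. The functors $\sigma_i=J_i\otimes_A-$ are the inverse spherical twists, and they define an action of $\Br$ (\cite{ST01,BT11,MY24}). Let $(D^{\le0},D^{\ge0})$ be the standard $t$-structure. We recall the following properties from these references.
\begin{enumerate}[(a)]
\item We have $\sigma_iP_l=P_l$ for $l\ne i$, and there is a triangle $\sigma_iP_i\to P_i\to S_i$.
\item We have $\sigma_iS_i=S_i[1]$. If $l$ is adjacent to $i$, then $\sigma_iS_l$ is the fiber of a nonzero map $S_l\to S_i[1]$. The other simple modules are fixed.
\item Positive braids map $D^{\le0}$ into itself, and their inverses map $D^{\ge0}$ into itself. Moreover, $\Delta D^{\le0}=D^{\le-1}$.
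\item A braid that permutes the $S_i$ is trivial.
\end{enumerate}

The next lemma is due to Hara and Wemyss \cite{HW22}. We recall the short argument.

\begin{lemma}\label{lem:HW}
Let $L_i\in\cD$ $(i\in I')$ satisfy $\Hom^{<0}(L_i,L_l)=0$ and $\dim\Hom(L_i,L_l)=\delta_{i,l}$. Then $|I'|\le|I|$. If equality holds, then $L_i\simeq\gamma S_{\pi(i)}$ for some $\gamma\in\Br$ and some bijection $\pi\colon I'\to I$.
\end{lemma}

\begin{proof}
By \cite{Miz14}, the torsion classes of $\Pi$-modules form the weak order on the Weyl group. In particular, the tilt at any of them is a braid translate of the standard $t$-structure.

Suppose that the extreme cohomologies of $L=\bigoplus L_i$ are in degrees $m<n$. Then $\Hom(H^nL,H^mL)=\Hom^{m-n}(L,L)=0$. Tilting at the torsion class generated by $H^nL$ therefore decreases $n-m$. So, after applying a braid, the $L_i$ are pairwise orthogonal bricks over $\Pi$.

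By \cite{Asa20}, these bricks label the lower covers of the torsion class they generate. There are at most $|I|$ lower covers. Equality holds only for the largest torsion class, whose labels are the $S_i$.
\end{proof}

\subsection{Rees algebras}
Let $K$ be the $2$-periodic endomorphism algebra of the sum of the nontrivial indecomposable matrix factorizations of the Kleinian singularity of type $I$. It is a dg algebra over $\C[v^{\pm1}]$, with $\deg v=-2$. We have $A\simeq\tau_{\le0}K$, since both are the dg quotient of the affine preprojective algebra by its extending vertex (\cite{KaY18,Boo21}). In this way we regard $A$ as a $\C[v]$-algebra, with $K=A[v^{-1}]$.

Let $\cM$ be the monoidal $\infty$-category of $\C[v]$-linear $A$-bimodules. Since $K$ is an algebra in $\cM$, the slice category $\cM_{/K}$ is monoidal. We have $J_i[v^{-1}]=K$. Hence a word in the $\sigma_i^{\pm1}$ representing $\gamma$ gives an invertible bimodule $J_\gamma$ with a map to $K$. Its cone $J_\gamma\otimes_A(K/A)$ lies in $\gamma D^{\ge1}$. We claim that
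\begin{equation}\label{eq:contr}
\operatorname{Map}_{\cM_{/K}}(X,J_\gamma)\text{ is contractible if }X\in\gamma D^{\le0}\text{ as a left module.}
\end{equation}
Indeed, $A$ and $\C[v]$ are connective. So the bar resolution for the right action shows that the space of bimodule maps from $X$ to $K/J_\gamma$ is contractible.

It follows that $J_\gamma$ depends only on $\gamma$, and that there is a canonical map $J_\gamma\to A$ when $\gamma$ is positive. For $\gamma=\Delta^2$, this map is $v\colon A[2]\to A$.

From now on, $b=\Delta^{18}b_0$ with $b_0\in\Br^+$, and
\[
\beta=b\Delta^2=\Delta^{20}b_0 .
\]

\begin{proposition}\label{prop:rees}
There is a dg algebra $R=R_b=\bigoplus_{t\in\Z}R_t$ over $\C[v,u]$, with an extra grading $t$ called the weight, that has the following properties. Here $v$ has weight $0$, while $u$ has weight $-1$ and degree $20$.
\begin{enumerate}[{\rm(i)}]
\item We have $R_0\simeq A$ and $R_t\simeq J_{\beta^t}$, and multiplication gives $R_t\otimes_AR_{t'}\simeq R_{t+t'}$.
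\item Multiplication by $s=v^9u$ is the canonical map $J_b=R_1[-2]\to A$.
\item If $b'=\gamma^{-1}b\gamma\in\Br^{\ge18}$, then there is a $\C[v,u]$-linear graded Morita equivalence from $R_{b'}$ to $R_b$. It acts by $\gamma$ on the weight zero parts of modules.
\end{enumerate}
\end{proposition}

\begin{proof}
The pairs $(t,X)$ with $X\simeq J_{b_0^t}$ form a full monoidal subcategory of $(\Z,\ge)\times\cM_{/K}$. By \eqref{eq:contr}, its projection to the ordered group $(\Z,\ge)$ is an equivalence. So $t\mapsto J_{b_0^t}$ extends in an essentially unique way to a monoidal functor $(\Z,\ge)\to\cM_{/K}$.

This functor defines a filtered $\C[v]$-algebra, or equivalently a graded algebra over $\C[v,u]$. We represent it by a dg algebra (\cite[\S4.1.8]{Lur17}) and shift its part of weight $t$ by $[20t]$. This gives (i) and (ii).

Conjugation by $J_\gamma$ is a monoidal autoequivalence of $\cM_{/K}$. By uniqueness, it carries the functor for $b$ to the functor for $b'$. Thus $R_{b'}$ is the graded endomorphism algebra of the generator $R_b\otimes_AJ_\gamma$, which gives (iii).
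\end{proof}

All $R$-modules below are graded by weight. By (i), $X\mapsto X_0$ is an equivalence $D(R)\simeq D(A)$, and we call $X_0$ the \emph{underlying object} of $X$. If $X$ is cofibrant, the complex $\Hom_R(X,Y)_t$ of maps of weight $t$ computes $\RHom_A(X_0,\beta^tY_0)$.

We have $\beta^{-1}D^{\ge0}\subset D^{\ge20}$. Together with \eqref{eq:CY}, this shows that if $X,Y\in\cD$ have cohomology in $[-a,0]$, then
\begin{equation}\label{eq:drift}
\Hom^j(X,\beta^tY)=0\qquad\text{for }|j|<20|t|-a-2 .
\end{equation}

\section{Singularity categories arising from $i$-boxes}\label{sec:C}

\subsection{The category $\cC_b$}
For a monomial $f\in\C[v,u]$, let $R/f$ denote the Koszul algebra $R[\xi]$, where $\xi$ is odd and graded central, $\xi^2=0$ and $d\xi=f$. Let $\Dfd(R/f)$ consist of the modules whose underlying object lies in $\cD$. The standard resolution of the diagonal of an exterior algebra gives, for $X$ cofibrant over $R$,
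\begin{equation}\label{eq:kos}
\RHom_{R/f}(X,Y)=\bigl(\Hom_R(X,Y)[[\chi]]_0,\ d+\chi[\xi,-]\bigr).
\end{equation}
Here $\chi$ is the Eisenbud operator (\cite{Eis80}), the subscript denotes weight zero, and composition is the product of series.

Take $f=s$. The weight zero part $B$ of $R/s$ is the cone of $J_b\to A$. It is connective with finite-dimensional cohomology, and $D(R/s)\simeq D(B)$. We define
\[
\cC_b=\Dfd(B)/\per B .
\]
In this case $\chi$ has degree $0$ and weight $1$. It is a natural map $X\to X\langle1\rangle$, where $X\langle1\rangle_t=X_{t+1}$. Its fiber $(R/s)\otimes_RX$ is perfect. Moreover, $\chi$ vanishes on $R/s$, and so it is nilpotent on perfect modules.

Hence $\cC_b$ is obtained by inverting $\chi$. Its morphism complexes are
\begin{equation}\label{eq:tate}
\cH(X,Y)=\Bigl\{\sum_{t\le t_0}\phi_t\Bigm| t_0\in\Z,\ \phi_t\in\Hom_R(X,Y)_t\Bigr\},
\end{equation}
with differential $d+[\xi,-]$. By \eqref{eq:drift}, only finitely many weights contribute to each cohomological degree. In particular, $\cC_b$ is Hom-finite.

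\subsection{Objects associated with $i$-boxes}
Fix an expression $\ii$ of $b$, and put
\[
p_k=\sigma_{i_1}\cdots\sigma_{i_k},\qquad N_k=p_{k-1}S_{i_k},\qquad
\cW[x,y]=\cD\cap p_{x-1}D^{\le0}\cap p_yD^{\ge1}.
\]
Then $N_k\in\cW[x,y]$ for $k\in[x,y]$. For an $i$-box $[a,a']$ of color $i$, define
\[
M[a,a']=\Cone(p_{a'}P_i\to p_{a-1}P_i).
\]
It is an iterated extension of the $N_k$ with $k\in[a,a']$ and $i_k=i$. These are its subquotients for the nested $t$-structures $p_kD^{\le0}$. So different boxes give non-isomorphic objects.

Suppose that $[a,a']$ is the largest box of color $i$ in $[x,y]$. Then $M[a,a']$ is also the cone of $p_yP_i\to p_{x-1}P_i$. Therefore, for $Y\in\cW[x,y]$,
\begin{equation}\label{eq:proj}
\begin{gathered}
\tau_{\le0}\RHom_A(M[a,a'],Y)=\RHom_A(p_{x-1}P_i,Y),\\
\Hom^1(M[a,a'],Y)=0 .
\end{gathered}
\end{equation}
In particular, $\End(M[a,a'])$ is a quotient of the local algebra $\End(P_i)$. By \eqref{eq:proj} and \eqref{eq:CY}, the sum of the objects in an admissible chain is \emph{rigid}, that is, it has no self-extension of degree $1$.

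Let $M_k$ be the object of the largest box of color $i_k$ in $[1,k]$. Set $M_{k^-}=0$ if $k^-$ does not exist. There is a triangle
\begin{equation}\label{eq:ext}
N_k\to M_k\to M_{k^-}\to N_k[1],\qquad\dim\Hom^1(M_{k^-},N_k)\le1 .
\end{equation}
The inequality holds because $\Hom(p_{k-1}P_{i_k},N_k)=\C$ and $\Hom^1(P_{i_k},N_k)=0$.

\begin{lemma}\label{lem:window}
Let $X,Y\in\Dfd(B)$ have underlying objects in $\cW[1,r]$.
\begin{enumerate}[{\rm(i)}]
\item We have $\Hom_B^j(X,Y)=\Hom_A^j(X,Y)$ for $j\le1$.
\item The complex $\RHom_B(X,B)$ is connective, and $\Hom^1_{\cC_b}(X,Y)=\Hom^1_B(X,Y)$. Moreover, $\tau_{\le0}\cH(X,Y)$ is the cone of
\[
\RHom_B(X,B)\otimes_BY\to\tau_{\le0}\RHom_B(X,Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\ge1$ we have $\beta^{-t}Y\in D^{\ge3}$, while $X\in D^{\le0}$. So the terms of \eqref{eq:kos} divisible by $\chi$ have no cohomology in degrees $\le2$. This gives (i).

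Since $R/s$ is coinduced from the $R$-module $\xi R$, we have $\RHom_B(X,B)=\RHom_A(X,J_b[1])$. By \eqref{eq:CY}, its $j$-th cohomology is dual to $H^{1-j}(b^{-1}X)$, which vanishes for $j\ge1$. Finally, the morphism complex in the quotient by $\per B$ is the cone of $\RHom_B(X,B)\otimes_BY\to\RHom_B(X,Y)$. The first term is connective, so (ii) follows.
\end{proof}

Each $\gamma S_i$ underlies an $R/v$-module, because the braid action is $\C[v]$-linear. Hence it underlies a $B$-module. By Lemma~\ref{lem:window}(i), every iterated extension of the $N_k$ then underlies a $B$-module that is unique up to isomorphism. We use the same notation for this module and for its image in $\cC_b$.

The frozen boxes give the indecomposable summands of $B$. By Lemma~\ref{lem:window}(ii), the other boxes remain indecomposable and pairwise non-isomorphic in $\cC_b$. We put
\[
T_\ii=\bigoplus_{k\text{ non-frozen}}M_k .
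\]

\subsection{Cluster structure}

\begin{theorem}\label{thm:cat}
Let $\ii$ be an expression of $b\in\Br^{\ge18}$. There are a rigid Jacobi-finite potential $W$ on $Q(\ii)$ and an equivalence $\cC_b\simeq\cC(Q(\ii),W)$ that takes $T_\ii$ to the standard cluster-tilting object. The non-frozen boxes of any admissible chain, for any expression of $b$, form a reachable cluster-tilting object.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\cE$ be the dg category with objects $M_1,\dots,M_r$ and morphism complexes $\tau_{\le0}\RHom_A$. Let $\Gamma_\ii$ be its quotient by the frozen objects. We show that
\begin{equation}\label{eq:gamma}
\Gamma_\ii\simeq\tau_{\le0}\REnd_{\cC_b}(T_\ii),\qquad
\cC_b\simeq\per\Gamma_\ii/\Dfd(\Gamma_\ii).
\end{equation}
The first formula is Lemma~\ref{lem:window}.

Let $E_k\in\per\cE$ be the cone of $M_k\to M_{k^-}$. By \eqref{eq:proj}, we have $\Hom^*(E_k,M_l)=0$ for $l<k$. Next, \eqref{eq:ext} shows that $\tau_{\le0}\RHom_A(p_{k-1}P_{i_k},M_k)=\C$. Since $\Hom^1(M_{k^-},M_k)=0$, the cone of $\cE(M_{k^-},M_k)\to\cE(M_k,M_k)$ is $\C$. So the $E_k$ form a full exceptional collection, and $\per\cE=\Dfd(\cE)$.

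Restriction to the frozen objects is a quotient functor $\Dfd(\cE)\to\Dfd(B)$ with kernel $\Dfd(\Gamma_\ii)$, as one sees by truncating its left adjoint. Thus $\cC_b$ is the quotient of $\per\cE$ by $\Dfd(\Gamma_\ii)$ and the frozen objects. Taking these two quotients in the other order gives \eqref{eq:gamma}.

\emph{Step 2.} Suppose that $\ii$ consists of $m$ copies of an expression of $c$. Orient $I$ so that $A/J_c=H$. Then $J_{c^j}=A_{\ge j}:=\bigoplus_{l\ge j}\theta^l$, and the $M_k$ in the $j$-th copy are the summands of $A/A_{\ge j}$. We set $A_{\ge j}=A$ for $j\le0$.

The complex $\RHom_A(A/A_{\ge j},A/A_{\ge j'})$ is the fiber of
\[
\bigoplus_{0\le l<j'}\theta^l\longrightarrow
\RHom_H(\theta^j,A/A_{\ge j'})=\bigoplus_{-j\le l<j'-j}\theta^l .
\]
This map is invertible on the common summands. The complex $\theta^l$ is connective for $l\ge0$, and it lies in positive degrees for $l<0$. Hence $\cE(j,j')=A_{\ge j'-j}/A_{\ge j'}$, where we suppress the colors.

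Let $\cG$ be the dg category with levels $j\in\Z$ and $\cG(j,j')=A_{\ge j'-j}$. The tensor product of $\cG(j,0)$ and $\cG(0,j')$ over $\cG(0,0)=A$ is $A_{\ge j'}$. So $\cE$ is the quotient of $\cG|_{[0,m]}$ by level $0$. Apply Lemma~\ref{lem:absorb} to the maps $1\colon j\to m$ for $j>m$, and its dual to the maps $1\colon0\to j$ for $j<0$. It follows that $\Gamma_\ii$ is the quotient of $\cG$ by all levels outside $[1,m-1]$.

Now $\cG$ is the $\Z$-covering of the polynomial algebra $A[z]$ in which $\theta$ raises the level and $z$ lowers it. Resolving the commutation relations for $z$ identifies $A[z]$ with the Ginzburg algebra of the tripled quiver with potential $\sum z[a,a^*]$. By (P4), $\Gamma_\ii$ is the Ginzburg algebra of the part of the covering in levels $[1,m-1]$. This quiver is $Q(\ii)$. Completion has no effect, since the potential is homogeneous and each $H^j(\Gamma_\ii)$ is finite-dimensional.

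In the Jacobian algebra, $z$ commutes with all arrows, and paths that leave these levels are zero. Every cycle contains $z$. Moving one $z$ once around the cycle shifts the whole cycle by one level. Repeating this gives zero, so the potential is rigid.

\emph{Step 3.} A commutation move permutes the $M_k$. A braid move at positions $k,k+1,k+2$ replaces $M_k$ by an indecomposable object with a different top, and permutes the others. The new sum is again rigid. So if $T_\ii$ is cluster-tilting, the braid move is its mutation at $M_k$ (\cite{IY08}). By (P1)--(P3) and \eqref{eq:gamma}, $\Gamma_\ii$ is therefore the Ginzburg algebra of a rigid potential on $Q(\ii)$ for every expression $\ii$ of $c^m$.

\emph{Step 4.} An arbitrary $\ii$ is a prefix of an expression $\widetilde\ii$ of some $c^m$. For $k>r$, map $M_k$ to the object of the same color that is frozen for $\ii$. By \eqref{eq:proj} and Lemma~\ref{lem:absorb}, $\Gamma_\ii$ is the quotient of $\Gamma_{\widetilde\ii}$ by the vertices outside $Q(\ii)$. The first assertion now follows from (P2), (P4) and \eqref{eq:gamma}.

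For the second assertion, apply the argument of Step 3 to braid moves and to box moves.
\end{proof}

\begin{corollary}\label{cor:lift}
Let $b$ and $b'$ be divisible by $\Delta^{18}$. Then every element of $\Iso(b',b)$ is induced by an equivalence $\cC_{b'}\to\cC_b$. Conversely, an equivalence that takes $T_{\ii'}$ to a reachable object induces an element of $\Iso(b',b)$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:cat} with (P2)--(P4) and Lemma~\ref{lem:pot}.
\end{proof}

\section{Winding numbers}\label{sec:wind}

\subsection{A grading on morphisms}
The following lemma is a multiplicative form of a splitting that goes back to Shamash \cite{Sha69}.

\begin{lemma}\label{lem:sharp}
Let $f,g\in\C[v,u]$ be monomials. Let $N,N'$ be cofibrant modules over $R/f=R[\varepsilon]$, viewed as $R/f^3g$-modules by $\xi=f^2g\varepsilon$. The $\chi$-linear map
\[
\phi\longmapsto\phi^\sharp=\phi+(-1)^{|\phi|}\chi fg\,\varepsilon\phi\varepsilon
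\]
is an automorphism of $\Hom_R(N,N')[[\chi]]$ that takes $d$ to $\delta=d+\chi[\xi,-]$. It fixes $R/f$-linear maps, and it respects composition in cohomology.
\end{lemma}

\begin{proof}
Since $\varepsilon^2=0$, the map is invertible and fixes $R/f$-linear maps. We have
\[
d(\varepsilon\phi\varepsilon)=-(-1)^{|\phi|}f[\varepsilon,\phi]-\varepsilon(d\phi)\varepsilon,
\qquad[\varepsilon,\varepsilon\phi\varepsilon]=0 .
\]
These identities give $\delta(\phi^\sharp)=(d\phi)^\sharp$.

For closed $\phi$ and $\psi$, put $\omega=[\varepsilon,\phi][\varepsilon,\psi]$. Expanding the products gives
\[
\phi^\sharp\psi^\sharp-(\phi\psi)^\sharp=(-1)^{|\phi|}\chi fg\,\omega .
\]
Now $d\omega=0$ and $[\varepsilon,\omega]=0$. Hence $f\omega=\delta(\varepsilon\omega)$ is a boundary.
\end{proof}

Let $F\colon\Dfd(R/v^3)\to\cC_b$ be the functor given by restriction. Let $\cK\subset\cD$ be the full subcategory of objects $Y$ for which $v\in\Hom^{-2}(Y,Y)$ vanishes. It contains every $\gamma S_i$.

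\begin{proposition}\label{prop:F}\leavevmode
\begin{enumerate}[{\rm(i)}]
\item For $N,N'\in\Dfd(R/v^3)$ there are isomorphisms, compatible with composition,
\[
\Hom^j_{\cC_b}(FN,FN')\simeq\bigoplus_{t\in\Z}\Hom^j_\cD(N,\beta^tN').
\]
For a morphism $\phi$ of $R/v^3$-modules, $F\phi$ is its underlying morphism, placed in the summand $t=0$.
\item The inclusion $\cK\to\cD$ lifts to an additive functor $\cK\to\Dfd(R/v^3)$ that commutes with shifts. Hence $F$ is defined on $\cK$. For a morphism $\phi$ in $\cK$ whose cone lies in $\cK$, we have $F(\Cone\phi)\simeq\Cone(F\phi)$.
\item If $Y,Y'\in\cK$ are indecomposable, then $\End(FY)$ is local. Moreover, $FY\simeq FY'$ if and only if $Y\simeq\beta^tY'$ for some $t$.
\item If $\gamma^{-1}b\gamma\in\Br^{\ge18}$ and $|j|\le17$, then
\[
\Hom^j_{\cC_b}(F\gamma S_i,F\gamma S_l)=\Hom^j_\cD(\gamma S_i,\gamma S_l).
\]
\end{enumerate}
\end{proposition}

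We say that the morphisms in the $t$-th summand of (i) have \emph{winding number} $t$.

\begin{proof}
For (i), apply Lemma~\ref{lem:sharp} with $(f,g)=(v^3,u)$, and use \eqref{eq:tate} and \eqref{eq:drift}. In particular, $FN$ depends only on the underlying object of $N$.

For (ii), apply the lemma with $(f,g)=(v,1)$. It lifts morphisms in $\cD$ between $R/v$-modules functorially to $\Dfd(R/v^3)$. Every $Y\in\cK$ is a summand of the object $Y\oplus Y[3]$ underlying the $R/v$-module $Y/v:=(R/v)\otimes_RY$. Idempotents split in $\Dfd(R/v^3)$, so the lift extends to $\cK$. The assertion on cones follows by taking the cone of the lifted morphism.

Part (iii) follows from (i) by the standard properties of graded algebras (\cite{GG82}): a finite-dimensional $\Z$-graded algebra with local degree zero part is local, and its components of nonzero degree lie in the radical. Part (iv) is \eqref{eq:drift} for $\gamma^{-1}\beta\gamma$.
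\end{proof}

\subsection{Lifting objects}
The next proof adapts the principle that rigid objects are gradable (cf.\ \cite{KMV11}).

\begin{theorem}\label{thm:lift}
Let $X\in\cC_b$ satisfy $\End(X)=\C$ and $\Hom^j(X,X)=0$ for $j=-2,1,4$. Then $X\simeq FL$ for an indecomposable object $L\in\cK$.
\end{theorem}

\begin{proof}
Represent $X$ by a cofibrant module over $R/s=R[\xi]$. Let $\overline X=X\oplus\varepsilon X$ be the cone of $v$, where $d\varepsilon=v$. Consider the triangle
\[
X[2]\xrightarrow{v}X\xrightarrow{\iota}\overline X\to X[3].
\]
By the assumptions, $\iota$ is a split monomorphism in $\cC_b$, and $\Hom^1_{\cC_b}(X,\overline X)=0$.

The operator $\eta=\xi-v^8u\varepsilon$ on $\overline X$ is closed, squares to zero, and anticommutes with $\varepsilon$. Let $\zeta$ be a variable of weight $1$ and degree $0$, and put
\[
N=(\overline X[[\zeta]],\ d+\zeta\eta).
\]
This is a module over $R/v=R[\varepsilon]$, and hence over $R/s$. Its underlying object has a complete filtration with quotients $\beta^{-n}\overline X$ for $n\ge0$. So its cohomology is bounded below and is finite-dimensional in each degree. Since $\xi=\eta+v^8u\varepsilon$ on $\overline X$, setting $\zeta=1$ defines a closed element of \eqref{eq:kos}. It is a morphism $\mathrm{ev}\colon N\to\overline X$ in $D(B)$.

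The complex $\cH(X,N)$ defined by \eqref{eq:tate} consists of the series $\sum_{t\le t_0}\phi_t(\zeta)$, where $\phi_t(\zeta)\in\Hom_R(X,\overline X)_t[\zeta]$ has degree at most $t_0-t$ in $\zeta$. We therefore have an exact sequence
\[
0\to\cH(X,N)\xrightarrow{1-\zeta}\cH(X,N)\xrightarrow{\mathrm{ev}}\cH(X,\overline X)\to0 .
\]

Filter $\cH(X,N)$ by $t$. For each fixed $t_0$ this filtration is complete. By \eqref{eq:drift}, its graded pieces outside a finite range of $t$, independent of $t_0$, have no cohomology in degrees $0,1,2$. Hence $H^1\cH(X,N)$ is a finitely generated $\C[\zeta]$-module.

Since $H^1\cH(X,\overline X)=0$, the map $1-\zeta$ is surjective on this module. It is therefore also injective. Thus $\mathrm{ev}$ is surjective on $H^0$, and $\iota$ lifts to a morphism $X\to N\langle n\rangle$ in $D(B)$ for some $n$.

As $X$ is bounded, this morphism factors through $N'=\tau_{\le a}(N\langle n\rangle)$ for large $a$. The module $N'$ lies in $\Dfd(R/v)$, and $\iota$ factors through $FN'$ in $\cC_b$. So $X$ is a summand of $FN'$. Decompose $N'$ in $\cK$ and apply Proposition~\ref{prop:F}(iii).
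\end{proof}

\section{Comparison of two cluster algebras}\label{sec:comp}

Throughout this section, $b$ and $b'$ are braids of types $I$ and $I'$, each divisible by the twentieth power of its half twist. Primes indicate the objects attached to $b'$.

\subsection{Equivalences and simple modules}

\begin{proposition}\label{prop:simples}
Let $\Phi\colon\cC_{b'}\to\cC_b$ be an equivalence. There are $\gamma\in\Br$ and an isomorphism of diagrams $\pi\colon I'\to I$ such that $\Phi F'S_i'\simeq F\gamma S_{\pi(i)}$ for all $i\in I'$.
\end{proposition}

\begin{proof}
\emph{Step 1: lifting the simple modules.} Put $X_i=\Phi F'S_i'$. By Proposition~\ref{prop:F}(iv) and Theorem~\ref{thm:lift}, we have $X_i\simeq FL_i$ for some $L_i\in\cK$.

The lines $\Hom^0(X_i,X_i)$ and $\Hom^2(X_i,X_i)$ have winding number zero, by \eqref{eq:CY}. For the same reason, the lines $\Hom^1(X_i,X_l)$ and $\Hom^1(X_l,X_i)$ have opposite winding numbers when $i,l$ are adjacent. Since $I'$ is a tree, we can make these zero by applying powers of $\beta$ to the $L_i$. Then, for $|j|\le17$,
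\begin{equation}\label{eq:range}
\Hom^j(L_i,\beta^tL_l)\simeq
\begin{cases}\Hom^j(S'_i,S'_l)&\text{if }t=0,\\0&\text{if }t\ne0.\end{cases}
\end{equation}
It remains to exclude morphisms between the $L_i$ in large negative degrees.

\emph{Step 2: lifting the modules $P_i'/v$.} Let $\mathcal L$ be the extension closure of the objects $L_i$ and $L_i[1]$. By \eqref{eq:range}, we have $\mathcal L\subset\cK$. Moreover, morphisms of degrees $-1,0,1$ between objects of $F\mathcal L$ have winding number zero.

Let $Y\in\cD'$ have cohomology in $[-1,0]$. It lies in $\cK'$, and it is an iterated extension of the $S_i'$ and $S_i'[1]$. By induction and Proposition~\ref{prop:F}(ii), we get $\Phi F'Y\in F\mathcal L$. In particular,
\[
\Phi F'(P_i'/v)\simeq FU_i\qquad\text{for some }U_i\in\mathcal L .
\]

\emph{Step 3: lifting a functor.} We construct a dg functor $\Psi\colon\per A'\to\Dfd(R/v^3)$ such that
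\begin{equation}\label{eq:Psi}
\Psi P_i'=U_i,\qquad F\Psi(Y)\simeq\Phi F'(Y/v)\quad\text{naturally in }Y .
\end{equation}
We must lift the action of $A'$ on $\bigoplus FU_i$ along the map
\[
\REnd_{R/v^3}\bigl(\textstyle\bigoplus U_i\bigr)\to\REnd_{\cC_b}\bigl(\bigoplus FU_i\bigr).
\]
We may assume that this is a surjection of dg algebras over $\C^{I'}$. By Step 2 and Proposition~\ref{prop:F}, it is surjective on $H^{-1}$, and on $H^0$ it has a section that is an algebra homomorphism.

Lift the arrows $a,a^*$ to cocycles whose classes are given by this section. Then $\sum[a,a^*]$ is a boundary. By surjectivity on $H^{-1}$, its primitive can be corrected by a cocycle so that it lifts the action of $\sum t_i$. Since $A'$ is freely generated by $a$, $a^*$ and $t_i$, this defines $\Psi$.

\emph{Step 4: comparing winding numbers.} Put $V=\bigoplus_{i,l,j}\Hom^j_{\cC_b}(X_i,X_l)$. It has two gradings $V=\bigoplus V_t=\bigoplus V_t'$, where
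\[
V_t=\bigoplus_{i,l}\Hom^*(L_i,\beta^tL_l),\qquad
V_t'=\bigoplus_{i,l}\Hom^*(S'_i,\beta'^tS'_l).
\]
Each $V_t$ is finite-dimensional. Each $V_t'$ is nonzero, because the $S_i'$ generate $\cD'$.

Let $Y=\beta'^tS_i'$. Then $\Phi F'Y\simeq X_i$, and $F\Psi Y\simeq X_i\oplus X_i[3]$ by \eqref{eq:Psi}. The natural map $Y\to Y/v$ gives a split monomorphism
\[
\iota_{t,i}\colon X_i\to F\Psi Y .
\]
Since $\Hom^{\pm3}(X_i,X_i)=0$, the morphism spaces between $X_i$ and $F\Psi Y$ are one-dimensional in both directions. So $\iota_{t,i}$ has a winding number $e(t,i)$, and its retraction has winding number $-e(t,i)$.

For $\phi\in\Hom^j(\beta'^tS_i',\beta'^{t'}S_l')$, naturality gives
\[
\iota_{t',l}\circ\Phi F'(\phi)=F(\Psi\phi)\circ\iota_{t,i}.
\]
By Proposition~\ref{prop:F}(i), $F(\Psi\phi)$ has winding number zero. Therefore $\Phi F'(\phi)$ has winding number $e(t,i)-e(t',l)$. Taking $t=t'$ and $j=1$, we see from \eqref{eq:range} that $e(t,i)=e(t)$ does not depend on $i$. Hence
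\[
0\ne V'_{t'-t}\subset V_{e(t)-e(t')}\qquad\text{for all }t,t' .
\]

Thus there is an integer $e$ with $V_t'\subset V_{et}$ for all $t$. Since $V_0$ is finite-dimensional, we have $e\ne0$. The $V_t'$ span $V$, so $V_0=V_0'$. In other words,
\[
\Hom^j(L_i,L_l)\simeq\Hom^j(S_i',S_l')\qquad\text{for every }j\in\Z .
\]

\emph{Step 5: conclusion.} Lemma~\ref{lem:HW} gives $|I'|\le|I|$, and the same argument for $\Phi^{-1}$ gives equality. So $L_i\simeq\gamma S_{\pi(i)}$. The spaces $\Hom^1(L_i,L_l)$ show that $\pi$ is an isomorphism of diagrams.
\end{proof}

We call such a pair $(\gamma,\pi)$ a \emph{type} of $\Phi$.

\begin{lemma}\label{lem:prop}
Let $\Phi$ have type $(\gamma,\pi)$. Suppose that $p\in\Br'^+$ has an expression all of whose prefixes $q$ satisfy $q^{-1}b'q\in\Br'^{\ge18}$. Then
\[
\Phi F'(pS_i')\simeq F\bigl(\gamma\pi(p)S_{\pi(i)}\bigr)\qquad(i\in I').
\]
\end{lemma}

\begin{proof}
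We pass from a prefix $q$ to $q\sigma_l$. If $i=l$, or if $i,l$ are not adjacent, then both sides are shifted or unchanged. If $i,l$ are adjacent, then both new objects are fibers of nonzero morphisms $\Phi F'(qS_i')\to\Phi F'(qS_l')[1]$, by Proposition~\ref{prop:F}(i) and (ii). This morphism space is one-dimensional by Proposition~\ref{prop:F}(iv).
\end{proof}

\begin{proposition}\label{prop:type}
Let $\Phi$ have type $(\gamma,\pi)$.
\begin{enumerate}[{\rm(i)}]
\item The types of $\Phi$ are exactly the pairs $(\beta^e\gamma,\pi)$ with $e\in\Z$.
\item We have $\gamma\pi(b')\gamma^{-1}=b$.
\item Two equivalences of the same type agree, up to isomorphism, on all reachable objects.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) These pairs are types, since $F(\beta Y)\simeq FY$. Let $(\gamma_1,\pi_1)$ be any type. By Proposition~\ref{prop:F}(iii), we have $\gamma_1S_{\pi_1(i)}\simeq\beta^{e_i}L_i$, where $L_i=\gamma S_{\pi(i)}$. For adjacent $i,l$, the line $\Hom^1(FL_i,FL_l)$ then has both winding number $0$ and winding number $e_l-e_i$. So all $e_i$ equal one integer $e$. The braid $\gamma^{-1}\beta^{-e}\gamma_1$ permutes the simple modules, and hence is trivial. It follows that $\pi_1=\pi$.

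(ii) Write $b'=\Delta'^{18}b_0'$, and apply Lemma~\ref{lem:prop} to $p=b_0'$. Since $\Delta'^{20}$ acts by $[20]$ and $F'(\beta'S_i')\simeq F'S_i'$, the pair $(\gamma\pi(\beta'),\pi)$ is a type of $\Phi$. By (i), we have $\gamma\pi(\beta')\gamma^{-1}=\beta^e$ for some $e$. Thus $\ell(\beta')=e\,\ell(\beta)$. By symmetry $\ell(\beta')$ divides $\ell(\beta)$, so $e=1$.

(iii) Choose an expression $\ii'$ of $b'$ that begins with twenty expressions of $\Delta'$. As in the proof of Lemma~\ref{lem:path}, each of its prefixes conjugates $b'$ into $\Br'^{\ge19}$. By Lemma~\ref{lem:prop}, the type determines the images of all $N_k'$.

By \eqref{eq:ext} and Lemma~\ref{lem:window}, $M_k'$ is the fiber of an element of $\Hom^1_{\cC_{b'}}(M'_{k^-},N_k')$, a space of dimension at most one. By induction, the type determines the image of each $M_k'$. Finally, equivalences commute with mutation.
\end{proof}

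\subsection{Cluster isomorphisms}
Let $\Conj(b',b)$ be the set of pairs $(\gamma,\pi)$ with $\gamma\pi(b')\gamma^{-1}=b$. Such pairs compose by $(\gamma,\pi)(\gamma',\pi')=(\gamma\pi(\gamma'),\pi\pi')$. The group $\langle\beta\rangle$ acts on $\Conj(b',b)$ by left multiplication on $\gamma$.

\begin{theorem}\label{thm:main}
Let $b$ and $b'$ be positive braids of finite $ADE$ types, each divisible by the twentieth power of its half twist. Taking the type of an equivalence gives a bijection
\[
\Iso(b',b)\xrightarrow{\ \sim\ }\langle b\Delta^2\rangle\backslash\Conj(b',b)
\]
that is compatible with composition. In particular, \eqref{eq:group} holds. Moreover, every equivalence $\cC_{b'}\to\cC_b$ preserves reachable objects.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:lift}, a cluster isomorphism is induced by an equivalence. The object $F'S_i'$ is reachable, because it is $M_1'$ for an expression that begins with $i$. So the type depends only on the cluster isomorphism. By Propositions~\ref{prop:simples} and~\ref{prop:type}, the map is well defined and injective.

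Each class contains a pair $(\gamma,\pi)$ with $\gamma$ positive. For such pairs, compatibility with composition follows from Lemmas~\ref{lem:path} and~\ref{lem:prop}.

We prove surjectivity. The identification $Q(\ii')=Q(\pi\ii')$ commutes with braid moves. So it takes $F'S_i'$ to $FS_{\pi(i)}$, and it has type $(1,\pi)$. It remains to realize $(\gamma,\mathrm{id})$ for positive $\gamma$.

First let $x$ and $x'=\sigma_i^{-1}x\sigma_i$ lie in $\Br^{\ge19}$. Write $x=\sigma_iy$ and $x'=y\sigma_i$, and let $\boldsymbol j$ be an expression of $y$. Proposition~\ref{prop:rees}(iii) gives an equivalence $\cC_{x'}\to\cC_x$. It acts by $\sigma_i$ on underlying objects, and it takes $F'Y$ to $F(\sigma_iY)$ for $Y\in\cK$.

The non-frozen summands $M_k'$ for $(\boldsymbol j,i)$ have their boxes inside $\boldsymbol j$. Their images are therefore the non-frozen boxes of the admissible chain for $(i,\boldsymbol j)$ that adds the positions in the order $2,3,\dots,r,1$. By Theorem~\ref{thm:cat} and Corollary~\ref{cor:lift}, the equivalence induces a cluster isomorphism. Composing these equivalences along the expression given by Lemma~\ref{lem:path}, we obtain a cluster isomorphism of type $(\gamma,\mathrm{id})$.

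The last assertion follows from surjectivity and Proposition~\ref{prop:type}.
\end{proof}

\begin{example}
Let $*$ be the involution of $I$ induced by the longest Weyl group element. Since $\Delta S_{i^*}=S_i[1]$, the shift functor of $\cC_b$ has type $\tau=(\Delta,*)$. This central element gives the Donaldson--Thomas transformation, and $\tau^2=\Delta^2$.

Let $I$ be of type $A_2$, and let $b=\Delta^{20}\sigma_1^a$ with $a\ge1$. The centralizer of $b$ in $\Br\rtimes\Aut(I)$ is the free abelian group on $\sigma_1$ and $\tau$, and $\beta=\tau^{22}\sigma_1^a$. Hence
\[
\mathsf G(b)\simeq\Z\times\Z/\gcd(a,22)\Z .
\]
\end{example}

\section{Connection to links and configurations of flags}\label{sec:links}

In type $A$, the diagram automorphism is conjugation by $\Delta$. Theorem~\ref{thm:main} therefore gives the following statement, of the kind conjectured for algebraic links in \cite{FPST22}.

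\begin{corollary}
Let $b$ and $b'$ be positive braids of type $A$, each divisible by the twentieth power of its half twist. Their quivers are mutation equivalent if and only if the braids have the same number of strands and are conjugate. In particular, the mutation class determines the link obtained by closing the braid.
\end{corollary}

The cluster structure on configurations of $n$ flags of type $I$ is the one attached to $b=\Delta^{n-2}$ (\cite{GS19,SW21}). Let $\Br^*\subset\Br$ be the subgroup fixed by $*$, which is the centralizer of $\Delta$.

\begin{corollary}
For $n\ge22$, the cluster modular group of the configuration space of $n$ flags is
\[
\bigl(\Br\rtimes\Aut(I)\bigr)/\langle\Delta^n\rangle\ \text{ for even }n,\qquad
\bigl(\Br^*\rtimes\Aut(I)\bigr)/\langle\Delta^n\rangle\ \text{ for odd }n .
\]
\end{corollary}

\section{Connection to quantum affine algebras}\label{sec:qaa}

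By \cite{KKOP25}, the cluster algebra of $b$ is categorified by a monoidal category $\mathcal C_{\mathfrak g}^{\mathbb D}(b)$ of modules over a quantum affine algebra. For $b\in\Br^{\ge20}$, Theorem~\ref{thm:main} shows that the exchange pattern of its monoidal seeds determines $b$ up to conjugation and diagram automorphisms.

The Hernandez--Leclerc category of level $m$ and type $I$ (\cite{HL10}) corresponds to $b=c^{m+1}$. Put $g=\gcd(m+1,h)$. Since $c^h=\Delta^2$ is central, $c^{m+1}$ and $c^g$ have the same centralizer. By Bessis \cite{Bes15}, $Z_{\Br}(c^g)$ is the braid group of the complex reflection group that centralizes the image of $c^g$ in the Weyl group.

\begin{corollary}
For $m+1\ge10h$, the cluster modular group of the Hernandez--Leclerc category of level $m$ is
\[
Z_{\Br\rtimes\Aut(I)}(c^g)\big/\langle c^{m+1+h}\rangle .
\]
\end{corollary}

In type $A_{k-1}$, this is the cluster modular group of $\mathrm{Gr}(k,n)$ for $n\ge11k$. It shows that the braid symmetries are faithful modulo the center, as expected in \cite{Fra20}. In the exceptional types, exceptional complex braid groups occur.

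\begin{example}
Let $I$ be of type $E_8$, so that $h=30$, and let $m\ge299$. The cluster modular group is the quotient of one of the following groups by the central element $c^{m+31}$:
\[
\begin{array}{c|l}
\gcd(m+1,30)&\text{group}\\\hline
1,\ 2&\text{the infinite cyclic group}\\
3,\ 6&\text{the braid group of the Shephard--Todd group }G_{16}\\
5,\ 10&\text{the braid group of the Shephard--Todd group }G_{32}\\
15,\ 30&\text{the braid group of type }E_8
\end{array}
\]
\end{example}

\end{document}
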